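\documentclass{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SymLog}{\mathrm{SymLog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Disjointness of all real rescalings]{Disjointness of all real rescalings of locally Hamiltonian flows with simple saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

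\begin{document}

\begin{abstract}
We study the rescalings $(\varphi_{\kappa t})_{t\in\R}$ of a minimal locally Hamiltonian flow with only simple saddles on a closed surface of genus $g\geq2$. Berk and Ulcigrai showed that, for a typical such flow, rational rescalings of different absolute values are disjoint in the sense of Furstenberg. We prove that any two \emph{real} rescalings of different absolute values are \emph{spectrally} disjoint. We also settle the case of opposite rescalings. The typical flow is disjoint from its inverse, unless $g=2$ and the two saddles have the same eigenvalues, in which case it is isomorphic to its inverse.

The main tool is an exact limit formula for the time that the flow takes to go around a long, nearly vertical cylinder. Using two cylinders of very different lengths, we find times along which the flow is far from mixing, while every slower rescaling mixes.
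\end{abstract}

\maketitle

\section{Introduction}
This paper determines which linear time-changes of a typical minimal area-preserving surface flow with simple saddles are disjoint from one another. We describe the context in \S\ref{sec:context} and state the results in \S\ref{sec:main}.

\subsection{Disjointness in parabolic dynamics}\label{sec:context}
\subsubsection{Disjointness of rescalings}
Let $\varphi_\R=(\varphi_t)_{t\in\R}$ be a probability-preserving flow. For $\kappa\neq0$, its \emph{rescaling} $\varphi^\kappa_\R$ is defined by $\varphi^\kappa_t=\varphi_{\kappa t}$. Two flows are \emph{disjoint}, in the sense of Furstenberg, if their only joining is the product measure. They are \emph{spectrally disjoint} if their maximal spectral types on zero-mean functions are mutually singular, which is a stronger property. The horocycle flow is isomorphic to all its positive rescalings, whereas a Baire generic flow is disjoint from its non-trivial rescalings \cite{DR}. Rational ratios are relevant to Sarnak's conjecture, through the criterion of \cite{BSZ}.

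\subsubsection{Earlier results for surface flows}
Kanigowski, Lema\'nczyk and Ulcigrai \cite{KLU} proved disjointness of rescalings for typical Arnold flows on the torus. Berk and Kanigowski \cite{BK} proved spectral disjointness of distinct positive rational rescalings for special flows over almost every rotation, under a roof with a symmetric logarithmic singularity.

In higher genus, a typical minimal flow with simple saddles is weakly mixing and not mixing, by results of Ulcigrai \cite{U1,U2}. Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} showed that its spectrum is singular, and that a typical pair of such flows is spectrally disjoint. Ku{\l}aga \cite{Ku} had constructed examples without self-similarities, using interval exchanges of bounded type. The closest result to ours is due to Berk and Ulcigrai \cite{BU}. For a typical flow, they prove that $\varphi^\kappa_\R$ and $\varphi^{\kappa'}_\R$ are Furstenberg disjoint when $\kappa,\kappa'$ are \emph{rational} and $|\kappa|\neq|\kappa'|$. They ask whether spectral disjointness holds, at least in genus two. The comparison of a flow with its inverse was studied for bounded roofs and for translation flows in \cite{BF,BFR}.

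\subsection{Main result and open questions}\label{sec:main}
Let $\cU_g$ be the class of locally Hamiltonian flows in genus $g$ whose fixed points are all simple saddles and which have no saddle loop homologous to zero. It contains every minimal flow with only simple saddles. As in \cite{BU}, \emph{typical} refers to the Katok fundamental class (see \S\ref{sec:locham}). At a saddle $z$, we write the eigenvalues of the linearized vector field as $\pm1/C_z$, with $C_z>0$.

\begin{thm}[Disjointness of real rescalings]\label{thm:main}
Let $g\geq2$. For a typical $\varphi_\R\in\cU_g$, the following hold for all $\kappa,\kappa'\in\R\setminus\{0\}$.
\begin{itemize}
\item[(a)] If $|\kappa|\neq|\kappa'|$, then $\varphi^\kappa_\R$ and $\varphi^{\kappa'}_\R$ are spectrally disjoint.
\item[(b)] If $g\geq3$, or if $g=2$ and the two saddles satisfy $C_{z_1}\neq C_{z_2}$, then $\varphi^\kappa_\R$ and $\varphi^{-\kappa}_\R$ are disjoint.
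\item[(c)] If $g=2$ and $C_{z_1}=C_{z_2}$, then $\varphi^\kappa_\R$ and $\varphi^{-\kappa}_\R$ are isomorphic.
\end{itemize}
\end{thm}

A flow and its inverse always have the same spectral type, so the range in (a) is optimal. Theorem~\ref{thm:main} therefore decides, for every pair of rescalings, both whether they are disjoint and whether they are spectrally disjoint.

Part (a) follows from a result on special flows over interval exchange transformations (IETs). Write $U_t$ for the Koopman operators and $L^2_0$ for the zero-mean functions. The class $\SymLog(T)$ of roofs with symmetric logarithmic singularities is given in Definition~\ref{def:symlog}.

\begin{thm}[Weak limits of rescalings]\label{thm:sf}
For every irreducible permutation of $d\geq2$ letters, almost every IET $T$ with this permutation has the following property. For every $f\in\SymLog(T)$, the special flow over $T$ under $f$ is weakly mixing, and there is a sequence $t_n\to\infty$ such that:
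\begin{itemize}
\item[(i)] $U_{t_n}$ converges weakly to an injective operator $W$ with dense range;
\item[(ii)] $U_{s_n}\to0$ weakly on $L^2_0$ whenever $s_n/t_n\to\kappa$ with $0<|\kappa|<1$.
\end{itemize}
In particular, any two real rescalings of different absolute values are spectrally disjoint.
\end{thm}

For $d=2$, this extends the theorem of \cite{BK} quoted above to irrational ratios.

\begin{cor}\label{cor:main}
For a typical $\varphi_\R\in\cU_g$, the maps $\varphi_s$ and $\varphi_{s'}$ are spectrally disjoint whenever $0<|s|<|s'|$. Outside case (c), the only joining of any finite family of distinct rescalings is the product measure.
\end{cor}

We do not treat minimal components bounded by saddle loops homologous to zero. Their roofs are asymmetric, the return times used below are not tight for them, and the question raised in \cite{BU} for these flows is left open.

\subsection{Strategy of the proof and return profiles}
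\subsubsection{Return profiles}
The flow is a time-change of the vertical flow on a translation surface. Consider a long, nearly vertical cylinder, and let $u\in(0,1)$ be the relative distance from its left boundary. We show that, for suitable cylinders, one turn takes time $a_n+F(u)+o(1)$, where $F$ is an explicit strictly convex function. We call $F$ the \emph{profile}.

Boundedness of $F$ on compact sets is a form of the cancellation discovered in \cite{U2}. The idea of combining this cancellation with rigidity through a local product structure comes from \cite{FKU}. Here we derive both from a discrepancy bound for the \emph{horizontal} flow, which also identifies the limit. We use none of the estimates of \cite{U2,FKU,BU}.

\subsubsection{Two cylinders}
As in \cite{BU}, we let the surface degenerate so that it follows a circle rotation. Our rotation is close to $1/M$ with $M\to\infty$. This gives a short cylinder, and a long one which winds $M$ times around it. The long cylinder provides the times $t_n$, and the limit $W$ is an integral operator, as in \cite{FL}. It is injective by an analyticity argument, as in \cite{BK}.

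During time $\kappa t_n$, the coordinate $u$ of the short cylinder advances by $\kappa$ modulo one. Every limit joining is then made of pieces with an extra invariance, under a time shift of $F(u+\kappa)-F(u)\neq0$, and this forces mixing. The use of extra invariance goes back to Ratner \cite{Ra}; see also \cite{KLU,BFR}. Mixing along multiples of rigidity times was obtained by shearing in \cite{FKU}.

\subsubsection{The inverse flow}
A non-trivial joining with the inverse forces $F(u)=F(1-u)$ for every cylinder of area greater than $1/2$. In case (b) we construct a cylinder for which this fails. In case (c), the hyperelliptic involution reduces the problem to a cohomological equation, which we solve.

\subsection{Structure of the paper}
Section~\ref{sec:background} contains background material, and Section~\ref{sec:criteria} the ergodic-theoretic criteria. Profiles are computed in Section~\ref{sec:BS}. Theorem~\ref{thm:sf} is proved in Section~\ref{sec:spectral}. Section~\ref{sec:inverse} deals with the inverse flow and completes the proofs.

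\section{Background material}\label{sec:background}

\subsection{Locally Hamiltonian flows and their special flow representations}\label{sec:locham}
\subsubsection{Typical flows}
Let $\cS$ be a closed connected oriented surface with a smooth area form $\omega$. A smooth closed $1$-form $\eta$ defines a vector field $V$ by $\imath_V\omega=\eta$, and its flow is called locally Hamiltonian. A flow in $\cU_g$ has a set $\Sigma$ of $2g-2$ saddles. Its \emph{periods} are the integrals of $\eta$ over a basis of $H_1(\cS,\Sigma;\mathbb Z)$. A property is \emph{typical} if it holds whenever the period vector avoids some Lebesgue null subset of $\R^{4g-3}$. If the periods are rationally independent, the flow has no saddle connections and is minimal.

\subsubsection{Roofs with logarithmic singularities}
Let $T$ be an IET of $I=[0,|I|)$, whose exchanged intervals have endpoints $0=\beta_0<\dots<\beta_d=|I|$. Let
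\[
E^+=\{\beta_0^+,\dots,\beta_{d-1}^+\},\qquad E^-=\{\beta_1^-,\dots,\beta_d^-\}
\]
be the sets of one-sided endpoints. Fix $r>0$ smaller than half the length of every exchanged interval. For $e=\beta_i^\pm$, put $f_e(x)=\log(r/|x-\beta_i|)$ if $0<\pm(x-\beta_i)<r$, and $f_e(x)=0$ otherwise.

\begin{defn}\label{def:symlog}
We write $f\in\SymLog(T)$ if $\inf f>0$ and $f=\sum_eC_ef_e+f_0$, where $f_0$ is absolutely continuous on each exchanged interval, $C_e\geq0$, and
\[
\sum_{e\in E^+}C_e=\sum_{e\in E^-}C_e=:C_f>0 .
\]
We set $L_f=\int_If_0'$.
\end{defn}

Birkhoff sums are written $S_kf=\sum_{j<k}f\circ T^j$. The special flow $T^f$ moves the points of $\{(x,s):0\leq s<f(x)\}$ upwards at unit speed, with $(x,f(x))$ identified with $(Tx,0)$.

\subsubsection{Reduction to special flows}
Let $\varphi_\R\in\cU_g$ have no saddle connections, and let $J$ be a compact transversal arc, parametrized by $\eta$. Cut $J$ at the points whose forward orbit reaches a saddle or an endpoint of $J$ before returning to the interior of $J$. The return map is an IET $T$, the flow boxes over its intervals tile $\cS$, and $\varphi_\R$ is isomorphic to $T^f$, where $f$ is the return time. Each side of a flow box contains at most one saddle.

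\begin{lemma}\label{lem:reduction}
The return time $f$ belongs to $\SymLog(T)$. We have $C_e=C_z$ if the side issuing from $e$ contains the saddle $z$, and $C_e=0$ if it contains no saddle. Moreover $L_f=0$, and the variation of $f_0'$ outside the $\eps$-neighbourhood of $\{\beta_i\}$ is $O(\log(1/\eps))$.
\end{lemma}

\begin{proof}
By the isochore Morse lemma \cite{CV}, near a saddle $z$ there are smooth coordinates in which $\eta=\pm d(ab)$ and the flow is $\dot a=a/A(ab)$, $\dot b=-b/A(ab)$. Here $A$ is smooth and $A(0)=C_z$. Choose $\delta$ so small that the box $|a|,|b|\leq\delta$ avoids $J$ and meets the sides of the flow boxes only along the axes. In each of the four sectors, the orbit $ab=h$ crosses this box in time $A(h)\log(\delta^2/|h|)$. The remaining part of the return time is smooth. This gives the values of $C_e$ and the bound on the variation. Each saddle lies on two left sides and two right sides, so the singularities are symmetric.

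The limit of $f_0$ at $e$ equals the time spent outside the saddle boxes along the side issuing from $e$, plus $C_e\log(\delta^2/r)$. The left sides together cover the same orbit arcs as the right sides. Hence these limits have the same sum over $E^+$ as over $E^-$, which means that $L_f=0$.
\end{proof}

We shall use the following transversal $I$. Start from any transversal, mark the first point at which each outgoing separatrix meets it, and let $I$ be the smallest subarc containing the marked points. Then $d=4g-3$, and $\beta_1,\dots,\beta_{d-1}$ correspond bijectively to the $4g-4$ incoming separatrices. If $\beta_i$ flows into $z$, then
\begin{equation}\label{eq:constants}
C_{\beta_i^+}=C_{\beta_i^-}=C_z,\qquad\text{while}\qquad C_{\beta_0^+}=C_{\beta_d^-}=0 .
\end{equation}
The lengths of the exchanged intervals are the periods of $\eta$ in an integer basis, and there are countably many such bases. So a property which holds for almost every such $T$, and for all the roofs which arise, is typical in $\cU_g$.

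\subsection{Translation surfaces and suspensions}\label{sec:surfaces}
We refer to \cite{Yo} for the standard facts in this subsection. We denote the vertical flow of a translation surface by $v_s$, and we count marked points among the cone points. Strata carry period coordinates $(x,y)$, given by the horizontal and vertical parts of the periods. The Teichm\"uller flow $g_t=\operatorname{diag}(e^t,e^{-t})$ is ergodic for the Masur--Veech measure on the area-one locus of each connected component $\cH$ of a stratum \cite{Ma,Ve}. The principal stratum $\cH(1^{2g-2})$ is connected \cite{KZ}.

An IET $T$ with irreducible permutation $\pi$ and length vector $\lambda$ has \emph{suspensions} $X=(\pi,\lambda,\tau)$. In each of them $I$ is a horizontal segment, $T$ is the return map of $v_s$ to $I$, and each $\beta_i$ is a cone point or is joined to one by a vertical segment. The pair $(\lambda,\tau)$ gives period coordinates, and the component $\cH$ depends only on the Rauzy class of $\pi$. Every Rauzy class contains a permutation which interchanges the first and last intervals \cite{Rau}. Conversely, every surface without vertical saddle connections is a suspension.

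By Fubini's theorem, almost every $T$ has an area-one suspension in any prescribed full measure subset of $\cH$. If $T$ comes from the transversal $I$ above, then $X\in\cH(1^{2g-2})$. There is then a homeomorphism $\cS\to X$ taking saddles to cone points, orbits to vertical leaves, and $\eta$ to $dx$.

\begin{lemma}[Discrepancy]\label{lem:disc}
For each $\cH$ there is $\alpha\in(0,1)$ with the following property. For almost every $X\in\cH$ and every horizontal segment $J\subset X$, there is $K_0$ such that the return map $R$ of $v_s$ to $J$ satisfies
\begin{equation}\label{eq:disc}
\Big|\#\{0\leq k<N:R^kx\in A\}-N\frac{|A|}{|J|}\Big|\leq K_0N^{1-\alpha}
\end{equation}
for all $x\in J$, all $N\geq1$ and all intervals $A\subset J$.
\end{lemma}

\begin{proof}
In genus one this is the classical estimate for almost every rotation. In higher genus we use the theorem of Athreya and Forni \cite{AF}. It provides $\alpha'>0$, depending only on the stratum, such that on every area-one surface and in almost every direction the following holds. The integral of any $\phi\in H^1$ along any non-singular orbit segment of length $t\geq1$ is $t\int\phi+O(\|\phi\|_{H^1}t^{1-\alpha'})$. By rotation invariance of the measure, this applies to the vertical flow on almost every $X$.

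Consider a rectangle of small fixed height over $A$. Its indicator lies between two $\eps^{-1}$-Lipschitz functions whose integrals differ by $O(\eps)$. Taking $\eps=t^{-\alpha'/2}$, we find that the orbit crosses $A$ exactly $t|A|+O(t^{1-\alpha'/2})$ times. Comparison with the case $A=J$ gives \eqref{eq:disc} for non-singular orbits. The remaining orbits are one-sided limits of these.
\end{proof}

In particular, almost every IET satisfies \eqref{eq:disc} and is ergodic.

\section{Return profiles and disjointness criteria}\label{sec:criteria}
In this section $\varphi_\R$ is an ergodic flow. After an isomorphism, we may assume that it is a continuous flow on a compact metric space $\Omega$, with invariant probability $\mu$. We recall that if $\varphi_\R$ is weakly mixing, then $\varphi_t$ is ergodic for every $t\neq0$.

\subsection{Return sequences}
\begin{defn}\label{def:return}
Let $F:(0,1)\to\R$ be continuous and let $0<m\leq1$. A \emph{return sequence with profile $F$ and mass $m$} consists of times $a_n\to\infty$ and measurable functions $u_n:\Omega\to[0,1]$ such that, for every $\eps>0$:
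\begin{itemize}
\item[(R1)] the law of $u_n$ converges to $m\,\Leb+(1-m)\delta_0$;
\item[(R2)] $u_n\circ\varphi_{a_n}-u_n\to0$ in measure, and $u_n\circ\varphi_s-u_n\to0$ in measure for each fixed $s$;
\item[(R3)] $\dist\big(\varphi_{a_n}p,\varphi_{-F(u_n(p))}p\big)\to0$ in measure on $\{\eps\leq u_n\leq1-\eps\}$;
\item[(R4)] for every $\delta\in\R$ there are times $s_n$ such that, for both signs, $u_n\circ\varphi_{\pm s_n}-u_n\to\pm\delta$ in measure on the set where $u_n$ and $u_n\pm\delta$ lie in $[\eps,1-\eps]$.
\end{itemize}
\end{defn}

Applying (R3) at $\varphi_{-a_n}p$, and using (R2) and uniform continuity, we see that (R3) also holds with $(a_n,F)$ replaced by $(-a_n,-F)$.

\begin{lemma}\label{lem:weaklimit}
If $m=1$, then $U_{a_n}\to\int_0^1U_{-F(u)}\,du$ weakly. If in addition $F$ is not constant, then $\varphi_\R$ is weakly mixing.
\end{lemma}

\begin{proof}
By (R2), any limit law of $(p,u_n(p))$ is invariant under $\varphi_\R\times\mathrm{id}$. By ergodicity and (R1), it equals $\mu\otimes\Leb$. For continuous $G,H$, condition (R3) now gives $\langle U_{a_n}G,H\rangle\to\int_0^1\langle U_{-F(u)}G,H\rangle\,du$. If $\xi$ is an eigenvalue, it follows that $|\int_0^1e^{-i\xi F(u)}du|=1$. When $F$ is not constant, this forces $\xi=0$.
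\end{proof}

From now on in this section, $\varphi_\R$ is weakly mixing and $(a_n,u_n)$ is a return sequence.

\begin{lemma}[Extra invariance]\label{lem:extra}
Fix $\sigma\in\{1,-1\}$, and let $\rho_n$ be joinings of $\varphi_\R$ and $\varphi_\R^\sigma$. Suppose that the law of $(p,p',u_n(p),u_n(p'))$ under $\rho_n$ converges to
\[
\Lambda=\int\rho_{u,u'}\otimes\delta_{(u,u')}\,d\nu(u,u').
\]
Then $\rho_{u,u'}$ is a joining for $\nu$-almost every $(u,u')$. It equals $\mu\otimes\mu$ for $\nu$-almost every $(u,u')\in(0,1)^2$ such that $F(u)\neq F(u')$.
\end{lemma}

\begin{proof}
Both marginals of $\rho_n$ equal $\mu$, so (R2) and (R3) hold in $\rho_n$-measure in each coordinate. By (R2), $\Lambda$ is invariant under $\varphi_s\times\varphi_{\sigma s}\times\mathrm{id}$. Hence almost every $\rho_{u,u'}$ is invariant under all the maps $\varphi_s\times\varphi_{\sigma s}$. Its marginals are invariant measures which average to the ergodic measure $\mu$, so they equal $\mu$.

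Now use the invariance of $\rho_n$ under $\varphi_{a_n}\times\varphi_{\sigma a_n}$, tested on continuous functions with compact support in $\Omega^2\times(0,1)^2$. By (R2) and (R3), for almost every $(u,u')\in(0,1)^2$ the measure $\rho_{u,u'}$ is invariant under $\varphi_{-F(u)}\times\varphi_{-\sigma F(u')}$. It is therefore invariant under $\mathrm{id}\times\varphi_{\sigma(F(u)-F(u'))}$. If $F(u)\neq F(u')$, the second factor is ergodic, and so $\rho_{u,u'}=\mu\otimes\mu$.
\end{proof}

\subsection{Two criteria}
\begin{prop}[Mixing criterion]\label{prop:mix}
Suppose that $m=1$ and that $F$ is strictly convex. Let $0<\kappa<1$. If $u_n\circ\varphi_{s_n}-u_n\to\kappa$ modulo one, in measure, then $U_{s_n}\to0$ weakly on $L_0^2$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:extra} with $\sigma=1$ to the joinings $\rho_n$ carried by the graphs of $\varphi_{s_n}$, along any subsequence for which the limit exists. Then $\nu$ is the law of $(u,u+\kappa\bmod1)$, with $u$ uniform. By strict convexity, $F(u+\kappa\bmod1)-F(u)$ is strictly monotone on $(0,1-\kappa)$ and on $(1-\kappa,1)$. So it has at most two zeros, and $\rho_n\to\mu\otimes\mu$.
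\end{proof}

\begin{prop}[Criterion for the inverse]\label{prop:inv}
Suppose that $m>1/2$ and that $F$ tends to $+\infty$ at both $0$ and $1$. If $\varphi_\R$ is not disjoint from $\varphi^{-1}_\R$, then $F(u)=F(1-u)$ for all $u$.
\end{prop}

\begin{proof}
There is an ergodic joining $\rho\neq\mu\otimes\mu$. Apply Lemma~\ref{lem:extra} with $\sigma=-1$ and $\rho_n=\rho$, along a subsequence. By ergodicity, $\rho_{u,u'}=\rho$ almost everywhere. Hence $F(u)=F(u')$ on $D=\operatorname{supp}\nu\cap(0,1)^2$. The set $D$ is non-empty, because $\nu((0,1)^2)\geq2m-1>0$.

Fix $(u,u')\in D$ and $\delta$ such that $(u+\delta,u'-\delta)\in(0,1)^2$. The joining $\rho$ is invariant under $\varphi_{s_n}\times\varphi_{-s_n}$, with $s_n$ as in (R4). It follows that $(u+\delta,u'-\delta)\in D$. Thus $F(u+\delta)=F(u'-\delta)$ for all such $\delta$. As $\delta$ increases to $\min(1-u,u')$, one side tends to infinity, so both do. Therefore $u'=1-u$, and the claim follows.
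\end{proof}

\section{Birkhoff sums along cylinders}\label{sec:BS}

\subsection{Regular renormalizations}
Fix a component $\cH$, and let $\alpha$ be given by Lemma~\ref{lem:disc}. A \emph{sequence of renormalizations} of $X$ is a sequence of surfaces $r_ng_{t_n}X$, with $r_n>0$ and $t_n\to+\infty$.

\begin{defn}\label{def:regular}
A surface $Y\in\cH$ is \emph{$K$-regular} if
\[
\Big|\#(\ell\cap\gamma)-\frac{|\ell|\,|\gamma|}{\area(Y)}\Big|\leq K(1+|\ell|)^{1-\alpha}
\]
for every horizontal segment $\ell$ and every vertical segment $\gamma$ with $|\gamma|\leq1$. Segments have no cone point in their interior, and intersections are counted with multiplicity.
\end{defn}

The next lemma says that regularity is essentially a condition on the vertical periods. The horizontal periods can then be prescribed exactly in the limit.

\begin{lemma}\label{lem:approx}
Let $(x_*,y_*)$ be the period coordinates of a surface in $\cH$. There exist $y$ arbitrarily close to $y_*$, a neighbourhood $\cO$ of $x_*$, and $K>0$ with the following property. For almost every $X\in\cH$, each surface $(x,y)$ with $x\in\cO$ is the limit of a sequence of $K$-regular renormalizations of $X$.
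\end{lemma}

\begin{proof}
After perturbing $y_*$, we may assume that there is no horizontal saddle connection. The surface is then a suspension for the \emph{horizontal} flow, over an IET $R$ of a vertical segment $J$. This presentation persists on a small product neighbourhood $\cO\times\cO'$ of $(x_*,y_*)$. The lengths of $R$ are linear coordinates for $y$, and the return time $h$ is constant on each exchanged interval. These lengths and return times are bounded above and below on $\cO\times\cO'$.

By Lemma~\ref{lem:disc}, for large $K_0$ the set $B\subset\cO'$ on which $R$ satisfies \eqref{eq:disc} has positive measure. We claim that all surfaces $Y\in\cO\times B$ are $K$-regular for a single $K$. Indeed, if $\ell$ meets $J$ in $N$ points, then
\[
|\ell|=S_Nh+O(1)=N\area(Y)/|J|+O\big((1+N)^{1-\alpha}\big),
\]
and $N=O(1+|\ell|)$. The segment $\gamma$ splits into boundedly many pieces, each of which lies in one rectangle of the suspension and projects to an interval of $J$. Hence
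\[
\#(\ell\cap\gamma)=N|\gamma|/|J|+O\big((1+N)^{1-\alpha}\big).
\]
These two estimates prove the claim.

Choose $y\in\cO'$ such that each of its neighbourhoods meets $B$ in positive measure. Consider the members $\mathcal V$ of a countable base of open sets for which $\mathcal V\cap(\cO\times B)$ has positive measure. By ergodicity of $g_t$, for almost every $X$ each of these intersections contains surfaces $rg_tX$ with $t$ arbitrarily large. These sets $\mathcal V$ include a neighbourhood base at each point $(x,y)$ with $x\in\cO$.
\end{proof}

\subsection{The profile of a cylinder}\label{sec:profile}
Let $T$ be an ergodic IET, and let $X$ be an area-one suspension with no vertical saddle connection. Let $f\in\SymLog(T)$. Multiplying $f$ by a constant only rescales time, so we assume that $\int_If=1$. Put $\varphi_\R=T^f$.

Let $h$ be the return time of $v_s$ to $I$. The map $(x,s)\mapsto v_{sh(x)/f(x)}x$ identifies $\varphi_\R$ with a time-change of the vertical flow, whose invariant measure $\mu$ is equivalent to area. By the ergodic theorem,
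\begin{equation}\label{eq:clock}
\varphi_sp=v_{\varsigma(p,s)}p,\qquad\text{where }\varsigma(p,s)/s\to1\text{ almost everywhere as }|s|\to\infty .
\end{equation}

Let $Y_n\to Y$ be a sequence of $K$-regular renormalizations of $X$. Let $Z$ be a maximal open vertical cylinder of $Y$, and put $m=\area(Z)/\area(Y)$. For large $n$, the cylinder $Z$ persists as a maximal cylinder of $Y_n$, and so gives a cylinder $Z_n\subset X$. In $X$, let $w_n$ be the length of its horizontal cross-segments, and let $(-\Delta_nw_n,c_n)$ be its core vector. Then
\[
c_n\to\infty,\qquad c_nw_n\to m,\qquad\Delta_n\to0 .
\]
Also $\Delta_n\neq0$, since $X$ has no closed vertical orbit.

For $p\in Z_n$, let $u_n(p)$ be the horizontal distance from $p$ to the left boundary, divided by $w_n$. Put $u_n=0$ outside $Z_n$. As long as the orbit remains in $Z_n$, we have
\begin{equation}\label{eq:drift}
u_n(v_sp)=u_n(p)+\Delta_ns/c_n ,
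\end{equation}
and $v_{c_n}p$ is the horizontal translate of $p$ by $\Delta_nw_n$.

A \emph{corner} of $Z$ is a sector of angle $\pi$ at a cone point, contained in $Z$. Each corner belongs to the left or to the right boundary of $Z$.

\begin{prop}[Return profiles]\label{prop:profile}
After passing to a subsequence, there are times $a_n$ with $a_n/c_n\to1$ such that $(a_n,u_n)$ is a return sequence of mass $m$. Its profile $F$ has the following properties.
\begin{itemize}
\item[(i)] If $m=1$, then $F$ is the function
\[
F_*(u)=-C_f\log\sin\pi u+L_f\,(u-\tfrac12),
\]
which depends neither on $Y$ nor on $K$.
\item[(ii)] Suppose that $(T,f)$ represents a flow in $\cU_g$ as in \eqref{eq:constants}. Then the constants $C_z$ can be assigned to the cone points of $Y$ so that
\[
\lim_{u\to0}u^2F''(u)=C_{\rm left},\qquad\lim_{u\to1}(1-u)^2F''(u)=C_{\rm right}.
\]
Here $C_{\rm left}$ and $C_{\rm right}$ are the sums of these constants over the left and the right corners of $Z$.
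\end{itemize}
\end{prop}

\begin{proof}
Fix a small $\eps>0$. All estimates below are for large $n$ and for $u\in[\eps,1-\eps]$.

\step{Step 1: the tower.}
Each $\beta_i$ is at bounded vertical distance from a cone point. By \eqref{eq:drift}, either $\beta_i\notin Z_n$, or $u_n(\beta_i)$ is within $o(1)$ of $\{0,1\}$. So $I$ meets the band $\{\eps/2\leq u_n\leq1-\eps/2\}$ in a number $q_n$ of full cross-segments, none of which contains a point $\beta_i$. The number $q_n$ does not depend on $\eps$. Parametrize one of these segments as $x_n(u)$, with $u_n(x_n(u))=u$. The points $T^kx_n(u)$, for $0\leq k<q_n$, visit each of the segments once, and
\[
T^{q_n}x_n(u)=x_n(u+\Delta_n).
\]
Define $F_{n,k}(u)=S_kf(x_n(u))$ for $0\leq k\leq q_n$, and $a_n=F_{n,q_n}(1/2)$.

The main term in Definition~\ref{def:regular} is invariant under diagonal matrices. In $Y_n$, the lengths corresponding to $w_n$ and $c_n$ are bounded above and below. Thus, for a horizontal segment $\ell\subset X$ of length $sw_n$ and a vertical segment $\gamma\subset X$ of length at most $c_n$,
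\begin{equation}\label{eq:count}
\#(\ell\cap\gamma)=s\,w_n|\gamma|+O\big((1+s)^{1-\alpha}\big).
\end{equation}
Taking $\ell=I$ gives $q_n/c_n\to|I|$, and hence $q_nw_n\to m|I|$.

\step{Step 2: the regular part.}
For $u<u'$ we have
\[
S_kf_0(x_n(u'))-S_kf_0(x_n(u))=\int_Qf_0',\qquad Q=\bigsqcup_{j<k}T^j[x_n(u),x_n(u')],
\]
and $|Q|=kw_n(u'-u)$. Since $f_0'\in L^1$, the functions $S_kf_0\circ x_n$ are equicontinuous, uniformly in $n$ and $k\leq q_n$. For $k=q_n$ we have $|Q\triangle TQ|\leq2w_n$. So every weak-$*$ limit of the indicators of these sets is $T$-invariant, hence constant. The integral therefore tends to $mL_f(u'-u)$.

\step{Step 3: cancellation in the singular part.}
Let $e=\beta_i^\pm$. Let $N_e(s)$ count the indices $j<k$ with $0<\pm(T^jx_n(u)-\beta_i)\leq sw_n$. Put $R_n=r/w_n$. For almost every $u$,
\[
\frac{d}{du}S_kf_e(x_n(u))=\mp\int_{(0,R_n]}\frac{dN_e(s)}s .
\]
By Step 1, $N_e(s)=0$ for $s<\eps/2$. By \eqref{eq:count},
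\[
N_e(s)=\theta s+O\big((1+s)^{1-\alpha}\big)\qquad(s\leq R_n),
\]
where $\theta$ depends on $n,k,u$ but \emph{not on $e$}. Integration by parts gives, for $1\leq A\leq R_n$,
\[
\int_{(A,R_n]}\frac{dN_e(s)}s=\theta\log\frac{R_n}A+O(A^{-\alpha}).
\]
The logarithmic terms cancel in the sum over $e$, by symmetry of the constants. Thus
\begin{equation}\label{eq:cancel}
\frac{d}{du}\sum_eC_eS_kf_e(x_n(u))
=\sum_{e\in E^-}C_e\int_{(0,A]}\frac{dN_e}s-\sum_{e\in E^+}C_e\int_{(0,A]}\frac{dN_e}s+O(A^{-\alpha}).
\end{equation}
With $A=1$, the right side is $O(1/\eps)$. Together with Step 2, this shows that the functions $F_{n,k}$ are equicontinuous on $[\eps,1-\eps]$, uniformly in $n$ and $k\leq q_n$.

\step{Step 4: the limit.}
Take $k=q_n$. In increasing order, the atoms of $dN_e$ are at $u+b^e_{n,j}$ if $e\in E^+$, and at $1-u+b^e_{n,j}$ if $e\in E^-$, for $j=0,1,\dots$. The numbers $b^e_{n,j}$ do not depend on $u$. Up to $o(1)$, they are the distances, in units of $w_n$, at which the horizontal ray from $e$ begins its successive crossings of $Z_n$. By \eqref{eq:count}, they are bounded for each $j$. Pass to a subsequence along which $b^e_{n,j}\to b^e_j$ for all $e$ and $j$. Then $b_0^e\geq0$ and $b_{j+1}^e\geq b_j^e+1$.

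In \eqref{eq:cancel}, let $n\to\infty$ and then $A\to\infty$. By bounded convergence and Step 2, $F_{n,q_n}-a_n$ converges locally uniformly to the function $F$ with $F(1/2)=0$ and
\begin{equation}\label{eq:F}
F'(u)=mL_f+\lim_{A\to\infty}\Bigg(\sum_{e\in E^-}\sum_{b^e_j\leq A}\frac{C_e}{1-u+b_j^e}-\sum_{e\in E^+}\sum_{b^e_j\leq A}\frac{C_e}{u+b_j^e}\Bigg).
\end{equation}
Here we have moved the cut-off by at most one, which changes the sums by $O(1/A)$. The differentiated series converges locally uniformly, so
\begin{equation}\label{eq:F2}
F''(u)=\sum_{e\in E^-}\sum_{j\geq0}\frac{C_e}{(1-u+b_j^e)^2}+\sum_{e\in E^+}\sum_{j\geq0}\frac{C_e}{(u+b_j^e)^2}.
\end{equation}

In $Y_n$, the point $\beta_i$ is at distance $o(1)$ from a cone point. Along a further subsequence, the ray from $e$ converges to a horizontal path in $Y$ which starts at a cone point. The numbers $b_j^e$ are the distances at which this path enters $Z$, in units of the width of $Z$.

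If $m=1$, the complement of $Z$ consists of vertical saddle connections, so $b_j^e=j$. Then \eqref{eq:F} reads $F'(u)=L_f-C_f\pi\cot\pi u$, which proves (i).

In case (ii), the point $\beta_i$, for $1\leq i<d$, lies on an incoming separatrix. The path from $\beta_i^\pm$ starts along the horizontal separatrix adjacent to it on the given side. This is a bijection between these one-sided endpoints and the horizontal separatrices of $Y$. Moreover $b_0^e=0$ exactly when the separatrix starts in a corner of $Z$. Such a corner is a left one for $e\in E^+$ and a right one for $e\in E^-$. So (ii) follows from \eqref{eq:constants} and \eqref{eq:F2}.

\step{Step 5: the conditions {\rm(R1)--(R4)}.}
For $x=T^kx_n(u)$ with $0\leq k<q_n$, the cocycle identity and Steps 3 and 4 give, uniformly,
\begin{equation}\label{eq:return}
S_{q_n}f(x)=F_{n,q_n}(u)+F_{n,k}(u+\Delta_n)-F_{n,k}(u)=a_n+F(u_n(x))+o(1).
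\end{equation}
These points $x$ form a set of measure bounded below, and $S_{q_n}f/q_n\to1/|I|$ in measure. Hence $a_n/c_n\to1$.

In the coordinates of the special flow,
\[
\varphi_{S_{q_n}f(x)}(x,s)=(x+\Delta_nw_n,s)\qquad\text{whenever }s<f(x+\Delta_nw_n).
\]
This is a translation which tends to zero. By Lusin's theorem, its displacement tends to zero in measure in the compact model $\Omega$ as well. Now \eqref{eq:return} and uniform continuity of the flow give (R3).

With respect to area, $u_n$ is uniformly distributed on $Z_n$. By \eqref{eq:drift}, $u_n$ is asymptotically invariant under each $v_s$. Since the vertical flow is ergodic, for continuous $\chi$ the functions $\chi(u_n)$ converge weak-$*$ to a constant. Integrating against the density of $\mu$ gives (R1).

By \eqref{eq:clock} and \eqref{eq:drift}, (R2) holds on $Z_n$. In particular, most points of $Z_n$ are mapped into $Z_n$ at the times in question. Since $\mu$ is invariant, most points of the complement are mapped into the complement, so (R2) holds there too. The same two formulas give (R4), with $s_n=\delta c_n/\Delta_n$.
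\end{proof}

\section{Two cylinders and spectral disjointness}\label{sec:spectral}

\subsection{The model surfaces}
In the Rauzy class of $T$, choose a permutation which interchanges the first and last intervals. Choose $\tau\in\R^d$ with
\[
\tau_2,\dots,\tau_d<0,\qquad\tau_1>|\tau_2|+\dots+|\tau_{d-1}|.
\]
These are open conditions, and they make $\tau$ a suspension datum. For $0\leq\vartheta<1/2$, put $\lambda^\vartheta=(1-\vartheta,0,\dots,0,\vartheta)$.

Let $P^\vartheta$ be the suspension polygon with sides $\zeta_j=(\lambda^\vartheta_j,\tau_j)$. Its upper line consists of $\zeta_1$, a vertical drop, and $\zeta_d$. Its lower line consists of $\zeta_d$, a vertical drop, and $\zeta_1$. The polygon is embedded and is a limit of ordinary suspension polygons, so it defines a surface $Y^\vartheta\in\cH$. Let $\xi\in[0,1]$ be the abscissa in the polygon.

The polygon $P^0$ is a parallelogram with vertical sides. Hence $Y^0$ is filled by one vertical cylinder, of width $1$ and circumference $c=|\tau_2|+\dots+|\tau_d|$. On $Y^\vartheta$, each passage of a vertical orbit through the upper line adds $\vartheta$ to $\xi$, modulo one. Vertical chords have length $c+O(\vartheta)$ for $\vartheta<\xi<1-\vartheta$, and length $O(1)$ elsewhere.

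Now take $\vartheta=1/M$, with $M$ a large integer. Every regular vertical orbit crosses each strip $j/M<\xi<(j+1)/M$ once and then closes. So $Y^{1/M}$ is also filled by one vertical cylinder, of circumference $c^{(M)}=Mc+O(1)$. For $0\leq s\leq c^{(M)}$, an orbit passes through the upper line $s/c+O(1)$ times in time $s$. Thus there is a constant $B$, independent of $M$, such that
\begin{equation}\label{eq:rotation}
\big\|\xi(v_sp)-\xi(p)-s/c^{(M)}\big\|_{\R/\mathbb Z}\leq B/M\qquad\text{for all }0\leq s\leq c^{(M)} .
\end{equation}

We apply Lemma~\ref{lem:approx} at $Y^0$ and change $\tau$ accordingly. We obtain a single $K$ such that, for almost every $X$, the surface $Y^0$ and all the $Y^{1/M}$ with $M$ large are limits of $K$-regular renormalizations of $X$.

\subsection{Proof of Theorem~\ref{thm:sf}}
Almost every $T$ is ergodic and has an area-one suspension $X$ with this property and with no vertical saddle connection. Fix such $T$ and $X$, and any $f\in\SymLog(T)$, normalized as in \S\ref{sec:profile}.

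\step{Step 1: the operator $W$.}
Proposition~\ref{prop:profile}(i) at $Y^0$ and Lemma~\ref{lem:weaklimit} show that $T^f$ is weakly mixing. Put
\[
W=\int_0^1U_{-F_*(u)}\,du .
\]
In the spectral representation, $W$ is multiplication by $w(\zeta)=\int_0^1e^{-i\zeta F_*(u)}du$. This function is holomorphic for $|\operatorname{Im}\zeta|<1/C_f$, and $w(0)=1$. So it has countably many zeros. The only atom of the spectral type is at $0$, by weak mixing. Therefore $W$ is injective and has dense range.

\step{Step 2: the long cylinder.}
Fix a large $M$, and take $K$-regular renormalizations $Y_{M,n}\to Y^{1/M}$. Let $b_{M,n}$ be the vertical length in $X$ which corresponds to the length $c^{(M)}$ in $Y_{M,n}$. Apply Proposition~\ref{prop:profile}(i) and Lemma~\ref{lem:weaklimit} to the cylinder of $Y^{1/M}$. Along a subsequence in $n$, we get times $a_{M,n}$ with
\[
a_{M,n}/b_{M,n}\to1,\qquad U_{a_{M,n}}\to W\quad\text{weakly}.
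\]
The limit $W$ does not depend on $M$.

Each $Y_{M,n}$ is given by a polygon close to $P^{1/M}$, so it has an abscissa function. Its vertical orbits follow those of $Y^{1/M}$ up to time $c^{(M)}$, except for a set of starting points whose measure tends to zero with $n$. Outside this set, \eqref{eq:rotation} holds on $Y_{M,n}$, with $2B$ in place of $B$.

The weak operator topology is metrizable on the unit ball. So we can choose $n=n(M)$ so large that the objects $Y_M=Y_{M,n}$, $t_M=a_{M,n}$ and $b_M=b_{M,n}$ satisfy the following, as $M\to\infty$:
\begin{itemize}
\item $(Y_M)$ is a sequence of $K$-regular renormalizations of $X$, and $Y_M\to Y^0$;
\item $t_M\to\infty$, $t_M/b_M\to1$, and $U_{t_M}\to W$ weakly;
\item the abscissa $\xi_M$ of $Y_M$, viewed as a function on $X$, satisfies
\begin{equation}\label{eq:rotation2}
\sup_{0\leq s\leq b_M}\big\|\xi_M(v_sp)-\xi_M(p)-s/b_M\big\|_{\R/\mathbb Z}\to0\quad\text{in measure}.
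\end{equation}
\end{itemize}
This proves (i).

\step{Step 3: the short cylinder.}
Apply Proposition~\ref{prop:profile}(i) again, now to the sequence $Y_M\to Y^0$ and the cylinder of $Y^0$. After passing to a subsequence in $M$, we obtain a return sequence $(a_M,u_M)$ of mass one, with the strictly convex profile $F_*$. On $Y^0$ the cylinder coordinate is the abscissa, so $u_M-\xi_M\to0$ in measure.

Suppose that $s_M/t_M\to\kappa\in(0,1)$. By \eqref{eq:clock}, $\varsigma(\cdot,s_M)/b_M\to\kappa$ in measure. By \eqref{eq:rotation2} and the invariance of $\mu$,
\[
u_M\circ\varphi_{s_M}-u_M\to\kappa\quad\text{modulo one, in measure}.
\]
Proposition~\ref{prop:mix} gives $U_{s_M}\to0$ weakly on $L^2_0$. Taking adjoints covers $\kappa\in(-1,0)$. This proves (ii).

\step{Step 4: spectral disjointness.}
After a common rescaling, it suffices to compare $\varphi_\R$ with $\varphi^\kappa_\R$ for $0<|\kappa|<1$. If their spectral types were not mutually singular, there would be a non-zero bounded operator $\Phi$ on $L_0^2$ with $\Phi U_t=U_{\kappa t}\Phi$ for all $t$. Passing to the limit along $t_M$ gives $\Phi W=0$. Since $WL_0^2$ is dense in $L_0^2$, we get $\Phi=0$, a contradiction.
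\qed

\section{The inverse flow and the end of the proof}\label{sec:inverse}
Throughout this section, $\varphi_\R\in\cU_g$ is represented as in \eqref{eq:constants}. The base $T$ satisfies Theorem~\ref{thm:sf}, and $X\in\cH(1^{2g-2})$ is an area-one suspension with no vertical saddle connection.

\subsection{Unbalanced cylinders}
\begin{prop}\label{prop:disjointinverse}
For almost every $X$, the following holds. If $g\geq3$, or if $g=2$ and $C_{z_1}\neq C_{z_2}$, then $\varphi_\R$ is disjoint from $\varphi_\R^{-1}$.
\end{prop}

\begin{proof}
We construct a surface $Y_*\in\cH(1^{2g-2})$ with a vertical cylinder $Z$ of relative area greater than $1/2$. It will satisfy $C_{\rm left}\neq C_{\rm right}$, however the constants $C_z$ are assigned to the cone points.

\step{Case $g=2$.}
Take vertical cylinders $Z$ and $Z'$ of circumference $1$, and $Z''$ of circumference $2$. Glue the right boundaries of $Z$ and $Z'$ to the left boundary of $Z''$, forming a figure eight. Glue their left boundaries to the right boundary of $Z''$ in the same way. The centres of the two figure eights are cone points of angle $4\pi$. The cylinder $Z$ has one left corner and one right corner, at different cone points. So $\{C_{\rm left},C_{\rm right}\}=\{C_{z_1},C_{z_2}\}$. We take $Z$ very wide.

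\step{Case $g\geq3$.}
Take a surface in $\cH(1^{2g-4})$ and one of its cone points $z''$. Slit the surface along a short vertical path through $z''$ which has angle $\pi$ on its left and $3\pi$ on its right. Slit a very large square torus along a vertical segment of the same length, and glue the two slits crosswise.

The ends of the slit become cone points $z,z'$ of angle $4\pi$. The two copies of $z''$ receive the angles $3\pi+\pi$ and $\pi+\pi$, so the first is a cone point and the second is regular. The resulting surface lies in $\cH(1^{2g-2})$. Let $Z$ be the complement, in the torus, of the closed vertical line containing the slit. The left corners of $Z$ are at $z,z'$, and its right corners are at $z,z',z''$. Hence $C_{\rm right}>C_{\rm left}$.

\smallskip
In both cases, a small change in the vertical periods of $Y_*$ keeps the boundary of $Z$ vertical. It also preserves the corners and the inequality $m>1/2$. The principal stratum is connected, so by Lemma~\ref{lem:approx} one such perturbation is a limit of $K$-regular renormalizations of almost every $X$.

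Proposition~\ref{prop:profile}(ii) now gives a return sequence of mass $m>1/2$. Its profile tends to $+\infty$ at both ends, since $C_{\rm left}$ and $C_{\rm right}$ are positive. It is not symmetric, since they are different. Proposition~\ref{prop:inv} completes the proof.
\end{proof}

\subsection{Reversibility in genus two}
Every $X\in\cH(1,1)$ has a hyperelliptic involution $\iota$. It has derivative $-\mathrm{Id}$, exchanges the two cone points, and has six fixed points. If there is no vertical saddle connection, then no fixed point lies on a vertical separatrix.

Cancellations coming from $\iota$ were exploited in \cite{Sch,CFKU,BTU}. The next lemma is a geometric version of the statement on induced symmetric IETs in \cite{BTW}.

Call a horizontal segment $J$ \emph{symmetric} if it is centred at a fixed point of $\iota$, and one of its endpoints is the first point at which some outgoing separatrix meets $J$. Without vertical saddle connections, every fixed point is the centre of arbitrarily short symmetric segments. Indeed, take a short centred segment, let $a$ be the first point at which a given outgoing separatrix meets it, and take the subsegment between $a$ and $\iota a$.

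\begin{lemma}\label{lem:symmetric}
Let $X\in\cH(1,1)$ have no vertical saddle connection, and let $J$ be symmetric. Then there are five flow boxes of $v_s$ over $J$, and $\iota$ maps each of them to itself by a half-turn.
\end{lemma}

\begin{proof}
The backward orbit of the endpoint $a$ reaches a cone point without meeting $J$. So does the forward orbit of $\iota a$. Hence $J$ is cut exactly at the last interior points of the four incoming separatrices, and there are five open rectangles. They are permuted by $\iota$, and their vertical sides lie on separatrices.

The five fixed points other than the centre of $J$ therefore lie in these open rectangles. A rectangle containing a fixed point is mapped to itself by a half-turn, and so contains exactly one. Thus all five rectangles are invariant.
\end{proof}

\begin{prop}\label{prop:reversible}
For almost every $X\in\cH(1,1)$, if $C_{z_1}=C_{z_2}$, then $\varphi_\R$ is isomorphic to $\varphi_\R^{-1}$.
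\end{prop}

\begin{proof}
\emph{Step 1: nested symmetric segments.}
Fix an area-one surface without vertical saddle connections, together with a symmetric segment at each of its six fixed points. These segments and their rectangles persist in a small neighbourhood $\mathcal V$, with dimensions bounded above and below. Let $D$ be a large constant. By the ergodic theorem, for almost every $X$ there are times $t_n$ with
\[
g_{t_n}X\in\mathcal V,\qquad t_{n+1}\geq t_n+D,\qquad t_{n+1}/t_n\to1 .
\]
Fix one fixed point of $\iota$ in $X$, and pull back the segments centred at it. For $D$ large enough, we get strictly nested symmetric segments $J_0\supset J_1\supset\cdots$. The rectangles over $J_n$ have heights comparable to $e^{t_n}$.

\step{Step 2: the cohomological equation.}
By sliding it along orbits, we regard $J_0$ as a smooth transversal in $\cS$. For the rest of this proof, $T$ and $f$ denote the return map and the return time for $J_0$. Lemmas~\ref{lem:reduction} and~\ref{lem:disc} apply to them.

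Let $\sigma$ be the map which reflects each of the five exchanged intervals in its midpoint. By Lemma~\ref{lem:symmetric}, $\iota$ maps the return segment starting at $x$ onto the one starting at $\sigma x$, reversing its direction. Therefore $\sigma T\sigma=T^{-1}$. It follows that $(x,s)\mapsto(\sigma x,f(x)-s)$ is an isomorphism from the inverse of $T^f$ to $T^{f\circ\sigma}$. Cohomologous roofs give isomorphic special flows, so it suffices to show that
\[
G=f-f\circ\sigma
\]
is a coboundary.

A rectangle has a cone point on its left side if and only if it has one on its right side. Since $C_{z_1}=C_{z_2}$, the singular part $\sum_eC_ef_e$ is $\sigma$-invariant. Thus $G=f_0-f_0\circ\sigma$ is absolutely continuous on each interval, and
\[
G\circ\sigma=-G,\qquad\int G'=2L_f=0 .
\]

\step{Step 3: decay of the induced sums.}
Let $A$ be the base of a rectangle over $J_n$, with $n\geq1$. The rectangle contains no endpoint and no cut point of $J_0$, because each of these points is joined to a cone point by a vertical segment which avoids $J_n$. So $A$ returns to $J_n$ after a constant number $q\asymp e^{t_n}$ of iterates of $T$. The intervals $T^kA$, for $k<q$, are disjoint, and $S_qG$ is absolutely continuous on $A$.

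The return segment of the midpoint $x_A$ of $A$ is $\iota$-invariant. Hence the set $\{T^kx_A:0\leq k<q\}$ is $\sigma$-invariant, and $S_qG(x_A)=0$. Consequently,
\[
\sup_A|S_qG|\leq\int_A|S_qG'| .
\]
Define $H$ by setting $G'$ equal to zero within distance $1/q$ of the points $\beta_i$, and then subtracting the mean. By Lemma~\ref{lem:reduction} and $\int G'=0$,
\[
\|G'-H\|_{L^1}=O(q^{-1}\log q),\qquad\operatorname{Var}H=O(\log q).
\]
Koksma's inequality and \eqref{eq:disc} give $\|S_qH\|_\infty=O(q^{1-\alpha}\log q)$. Since $q|A|\leq|J_0|$, we obtain
\begin{equation}\label{eq:decay}
\sup_A|S_qG|\leq\|G'-H\|_{L^1}+|A|\,\|S_qH\|_\infty=O\big(t_ne^{-\alpha t_n}\big).
\end{equation}

\step{Step 4: bounded sums.}
We use the usual decomposition of an orbit into returns \cite{Zo,MMY}. Given an orbit segment of $T$, remove the complete returns to the smallest $J_n$ that it visits. Then remove the complete returns to $J_{n-1}$ from the two remaining ends, and continue down to $J_0$. At level $n$ this uses $O(e^{t_{n+1}-t_n})$ returns. The function $G$ is bounded, which handles level $0$. By \eqref{eq:decay}, for almost every $x$ and all $N$,
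\[
|S_NG(x)|\leq\mathrm{const}\cdot\Big(1+\sum_{n\geq1}t_n\,e^{t_{n+1}-t_n-\alpha t_n}\Big).
\]
The series converges, because $t_{n+1}-t_n=o(t_n)$ and $t_n$ grows at least linearly. So $\psi=\limsup_NS_NG$ is bounded, and it satisfies $G=\psi-\psi\circ T$.
\end{proof}

\subsection{Final arguments}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For almost every $T$, Theorem~\ref{thm:sf} holds, and $T$ has a suspension satisfying Proposition~\ref{prop:disjointinverse} and, if $g=2$, Proposition~\ref{prop:reversible}. These conditions do not involve the roof. By \S\ref{sec:locham}, they hold for a typical flow in $\cU_g$.

Part (a) is the last assertion of Theorem~\ref{thm:sf}. The two propositions give (b) and (c) for $\kappa=1$. Rescaling both flows by the same factor changes neither their joinings nor their isomorphisms, so the general case follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
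Let $0<|s|<|s'|$, and let $t_n$ be given by Theorem~\ref{thm:sf}. Choose integers $k_n$ such that $k_ns'-t_n$ is bounded. Along a subsequence, it converges to some $b$. Then $U_{s'}^{k_n}\to U_bW$, while $U_s^{k_n}\to0$ on $L_0^2$. As before, every bounded operator $\Phi$ on $L_0^2$ with $\Phi U_{s'}=U_s\Phi$ vanishes. This proves the first assertion.

For the second, we argue by induction on the size of the family. Rescale time so that the largest absolute value of a parameter is $1$. Split the family into the one or two flows with parameter $\pm1$, and the others. By Theorem~\ref{thm:main}(b) and the induction hypothesis, any joining restricts to the product measure on each of these two groups.

Along $t_n$, the Koopman operators of the first product converge weakly to $W$, $W^*$ or $W\otimes W^*$. Each of these has dense range. The Koopman operators of the second product converge weakly to the projection onto the constants. Hence the Markov operator of the joining, from the first product to the second, takes values in the constants. So the joining is the product measure.
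\end{proof}

\end{document}
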